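\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\TN}{\mathcal{N}}
\DeclareMathOperator*{\res}{res}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The Geng--Xue inverse spectral problem\\ for arbitrary positive measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the inverse spectral problem for the two Lax operators of the Geng--Xue equation when the coefficients $g$ and $h$ are arbitrary finite positive measures. We determine exactly which spectral data occur. The data determine $g$ and $h$ if their absolutely continuous parts overlap in every interval, and continuous densities are determined if and only if they have the same support. For the cubic string and its dual, which belong to the Degasperis--Procesi and Novikov equations, uniqueness holds for every finite positive measure; for the dual string this gives a bijection of Krein type. For two independent measures the corresponding statement is false: different pairs of non-atomic measures of full support can have identical spectral data. The uniqueness proofs rest on a $\cos\pi\rho$ theorem, and the counterexample on braid relations in a loop group.
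\end{abstract}

\section{Introduction}

We are going to treat, for general positive measures, an inverse spectral problem that has so far been solved for finitely many point masses. It comes from the integrable system
\begin{equation}
\begin{gathered}
m_t+(m_xu+3mu_x)v=0,\qquad n_t+(n_xv+3nv_x)u=0,\\
m=u-u_{xx},\qquad n=v-v_{xx},
\end{gathered}
\end{equation}
of Geng and Xue \cite{GX}. With $y=\tanh x$, $g=m\cosh^3x$ and $h=n\cosh^3x$, the spatial part of one of its Lax pairs leads to
\begin{equation}\label{eq:problem}
\frac{\partial}{\partial y}\begin{pmatrix}\phi_1\\\phi_2\\\phi_3\end{pmatrix}
=\begin{pmatrix}0&h&0\\0&0&g\\-\lambda&0&0\end{pmatrix}
\begin{pmatrix}\phi_1\\\phi_2\\\phi_3\end{pmatrix},
\qquad \phi_2(-1)=\phi_3(-1)=\phi_3(1)=0 .
\end{equation}
The other Lax pair leads to the \emph{twin} problem, in which $g$ and $h$ change places. The task is to recover $g$ and $h$ from the two spectra and the two Weyl functions.

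The model for such a theory is Krein's treatment of the string $-\phi''=\lambda g\phi$. There the Weyl function determines an arbitrary mass distribution, as a consequence of the ordering theorem of de Branges \cite{dB,DM}. The third-order relatives of the string have mainly been studied for finitely many masses, which correspond to peakon solutions; see the survey \cite{survey}. The \emph{cubic string} $-\phi'''=\lambda g\phi$ of the Degasperis--Procesi equation was handled in \cite{LS05}. The \emph{dual cubic string} of Novikov's equation, which is \eqref{eq:problem} with $g=h$, was handled in \cite{HLS}.

For two measures, Lundmark and Szmigielski \cite{LS} proved that the spectral map is a bijection, with an explicit inverse, when $g$ and $h$ have $K\ge2$ atoms each and the atoms interlace. Shuaib and Lundmark \cite{SL} obtained the peakon solutions for all finite configurations without common atoms; there the spectral data must be supplemented by further parameters. Inverse theory for third-order operators with a constant weight is well developed \cite{Yurko,Bond}, and a step-like cubic string is treated in \cite{Zol}. That work relies on asymptotics of solutions which are not available for general measures. We know of no earlier uniqueness theorem for arbitrary measures, even for the cubic string.

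The statement one would like is a Krein-type bijection for all pairs of finite positive measures with the same support. (Some condition on the supports is needed: on an interval where $h=0$, only two moments of $g$ enter \eqref{eq:problem}.) We prove the following.
\begin{itemize}
\item The range of the spectral map can be described completely (Theorem~\ref{thm:range}).
\item Uniqueness holds if the absolutely continuous parts of $g$ and $h$ overlap in every interval. For continuous densities it holds if and only if the supports are equal (Theorem~\ref{thm:tau}, Corollary~\ref{cor:unique}).
\item For the dual cubic string the desired bijection holds for all finite positive measures, and every cubic string of finite mass is determined by its Weyl function (Theorem~\ref{thm:sym}, Corollaries~\ref{cor:novikov} and~\ref{cor:dp}).
\item For two independent measures the desired statement is false, even for non-atomic measures of full support (Theorem~\ref{thm:counter}).
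\end{itemize}

Several ideas are borrowed. Existence by approximation with discrete strings is classical in Krein's theory; see for example \cite{Eck}. The matrix $G$ in Section~\ref{sec:compare} is the one used in the method of spectral mappings \cite{Yurko}, and Appendix~\ref{app:proof} is modelled on de Branges's proof of his ordering theorem. Our transition matrices are totally nonnegative loops in the sense of Lam and Pylyavskyy \cite{LP}, who showed by moving a factor along an infinite product of Chevalley generators that such products need not determine their factors. Section~\ref{sec:counter} uses the same elementary move to build examples with no discrete part at all.

Appendix~\ref{app:notation} lists the main notation.

\section{Forward spectral problem}

\subsection{Measures as curves}

Throughout, $z=-\lambda$. At a common atom of $g$ and $h$, equation \eqref{eq:problem} multiplies a Dirac delta by a discontinuous function. Such atoms arise as limits of interlacing ones, so we must allow them. A change of independent variable removes the ambiguity.

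\begin{definition}
A \emph{string} is a curve $\gamma=(\gamma_1,\gamma_2,\gamma_3)\colon[0,T]\to\R^3$ with nondecreasing components, $\gamma(0)=0$ and $\gamma_1+\gamma_2+\gamma_3=t$. Its equation is
\begin{equation}\label{eq:ode}
\phi_j'=\gamma_j'\,\phi_{j+1},\qquad\text{where }\phi_{j+3}=z\phi_j,\quad\gamma_{j+3}=\gamma_j .
\end{equation}
The string is \emph{normalized} if $\gamma_3(T)=2$. Its \emph{twin}, indicated by a tilde, has $\gamma_1$ and $\gamma_2$ interchanged. A point $t>0$ is a \emph{left limit point} if $\gamma_j(t')<\gamma_j(t)$ for all $j$ and all $t'<t$.
\end{definition}

Finite positive measures $g,h$ on $[-1,1]$ give the normalized string that traces the graph of $y\mapsto(h[-1,y],\,g[-1,y],\,1+y)$, with jumps bridged by straight segments. Then \eqref{eq:ode} is the differential equation in \eqref{eq:problem}. Conversely, a normalized string defines such measures, and they determine it except for the bridges at common atoms. A bridge at atoms of sizes $g_0,h_0$ contributes the factor
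\[
\begin{pmatrix}1&h_0&\vartheta g_0h_0\\0&1&g_0\\0&0&1\end{pmatrix},\qquad 0\le\vartheta\le1 .
\]
The straight bridge has $\vartheta=\frac12$, which is the convention of \cite{HLS}.

We extend strings as constants for $t>T$ and use the uniform metric. The space of strings is complete, and the strings with $T\le T_0$ form a compact subset.

\subsection{Transition matrices}

Let $U(t,t';z)$ be the propagator of \eqref{eq:ode} from $t'$ to $t$. Put $U(t)=U(t,0)$, and call $S=U(T)$ the \emph{transition matrix}. We have $\det U=1$. The Picard series shows that $U$ depends continuously on the string, and that its entries are entire functions of order at most $\frac13$ with nonnegative Taylor coefficients. At $z=0$ the matrix $U(t)$ is upper unitriangular, with $U_{12}=\gamma_1$, $U_{23}=\gamma_2$ and $\partial_zU_{31}=\gamma_3$. Thus $U(t)$ determines $\gamma(t)$, and hence $t$.

Segments of length $a$ parallel to the axes have the propagators
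\[
e_1(a)=I+aE_{12},\qquad e_2(a)=I+aE_{23},\qquad e_3(a)=I+azE_{31}.
\]
We call $e_j(a)$ a \emph{letter} of \emph{type} $j$ and \emph{weight} $a$. Strings made of finitely many letters are dense.

There are two symmetries, both checked letter by letter. The first, from \cite{LS}, is
\begin{equation}\label{eq:twin}
\tilde U(z)=J\,U(-z)^{-T}J,\qquad J=\begin{pmatrix}0&0&1\\0&-1&0\\1&0&0\end{pmatrix}.
\end{equation}
The second is \emph{reversal}: traversing the twin backwards gives a string whose transition matrix is $S$ reflected in the antidiagonal.

Let $\Omega=\C\setminus(-\infty,0]$. A \emph{Stieltjes function} has the form $w(z)=c+\int_{[0,\infty)}(z+x)^{-1}d\sigma(x)$ with $c\ge0$ and $\sigma\ge0$. Equivalently, $w$ is analytic in $\Omega$, nonnegative for $z>0$, and has nonpositive imaginary part in the upper half-plane. For $z=re^{i\theta}$ with $0\le\theta<\pi$ we have $\arg w\in[-\theta,0]$ if $w\not\equiv0$, and $|w(z)|\le w(1)/\cos\frac\theta2$ if $r\ge1$. Also $w\to c$ along every ray in $\Omega$.

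\begin{lemma}\label{lem:sector}
Let $\phi$ be a column of $U(t,t')$ and $\eta$ a row of $U(t'',t)$, where $t'\le t\le t''$. Each entry vanishes identically or has no zeros in $\Omega$. Whenever the denominator is not identically zero, $\phi_i/\phi_j$ is a Stieltjes function for $i<j\le i+3$, and so is $\eta_j/\eta_i$ for $1\le i<j\le3$. Moreover,
\begin{equation}\label{eq:sector}
|\eta\phi|\ge\cos\tfrac\theta2\,\sum_{j=1}^3|\eta_j\phi_j|,\qquad z=re^{i\theta},\ |\theta|<\pi .
\end{equation}
\end{lemma}

\begin{proof}
Let $0\le\theta<\pi$. Consider sequences of nonzero numbers $\phi_j$ with arguments $\alpha_j\le\alpha_{j+1}$, where $\alpha_{j+3}=\alpha_j+\theta$. Positive initial vectors give such sequences. A letter replaces $\phi_j$ by $\phi_j+a\phi_{j+1}$, which is nonzero and has argument in $[\alpha_j,\alpha_{j+1}]$, so it preserves the property. This proves the claims about $\phi$ for finitely many letters and positive initial vectors. The general case follows by passing to the limit, using Hurwitz's theorem. Rows are handled by reversal.

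Take the branches of the argument that vanish for $z>0$. The arguments of any two nonzero terms $\eta_j\phi_j$ then differ by at most $|\theta|$. So these terms lie in a sector of opening $|\theta|$, which gives \eqref{eq:sector}.
\end{proof}

\begin{lemma}\label{lem:end}
Let $\phi(t)$ be a column of $U(t)$, let $t'<t$, and suppose that $\phi_{j+1}(t)\not\equiv0$ and $\kappa=\iint_{t'<u<v<t}d\gamma_{j+2}(u)\,d\gamma_{j+1}(v)>0$. Then
\[
\lim_{z\to+\infty}\phi_j(t)/\phi_{j+1}(t)\le\gamma_j(t)-\gamma_j(t').
\]
In particular, at a left limit point all three limits are zero.
\end{lemma}

\begin{proof}
For $z>0$ all components are nonnegative and nondecreasing in $t$. Hence $\phi_j(t)\le\phi_j(t')+(\gamma_j(t)-\gamma_j(t'))\phi_{j+1}(t)$ and $\phi_{j+1}(t)\ge\kappa z\phi_j(t')$.
\end{proof}

\subsection{Weyl functions}

Let the string be normalized. The eigenvalues of \eqref{eq:problem} correspond to the zeros of $S_{31}$. By Lemma~\ref{lem:sector} and Hadamard's theorem,
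\[
\begin{aligned}
S_{31}&=2zA(z), & A(z)&=\prod_{i=1}^p\Bigl(1+\frac z{\lambda_i}\Bigr),\\
\tilde S_{31}&=2z\tilde A(z), & \tilde A(z)&=\prod_{j=1}^q\Bigl(1+\frac z{\mu_j}\Bigr),
\end{aligned}
\]
with $\lambda_i,\mu_j>0$ and $0\le p,q\le\infty$. The \emph{Weyl functions}
\[
W=\frac{S_{21}}{S_{31}},\qquad Z=\frac{S_{11}}{S_{31}},\qquad W^*=\frac{S_{32}}{S_{31}},\qquad Z^*=\frac{S_{33}}{S_{31}}
\]
and their twins are Stieltjes functions. (They are the negatives of those in \cite{LS}.) Their poles are simple and the first column of $S$ never vanishes, so the zeros of $S_{31}$ are simple. The same holds for $\tilde S_{31}$.

By \eqref{eq:twin}, the $2\times2$ minors of $S(z)$ are the entries of $\tilde S(-z)$. Gaussian elimination starting from the corner $S_{31}$ therefore gives
\begin{equation}\label{eq:bruhat}
S=\mathcal W\begin{pmatrix}0&0&-1/(2z\tilde A(-z))\\0&\tilde A(-z)/A(z)&0\\2zA(z)&0&0\end{pmatrix}\mathcal W^*,
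\end{equation}
where
\[
\mathcal W=\begin{pmatrix}1&\tilde W(-z)&Z(z)\\0&1&W(z)\\0&0&1\end{pmatrix},\qquad
\mathcal W^*=\begin{pmatrix}1&W^*(z)&Z^*(z)\\0&1&\tilde W^*(-z)\\0&0&1\end{pmatrix}.
\]
It also gives $Z(z)+\tilde Z(-z)=W(z)\tilde W(-z)$ and the same identity with stars.

Let $N$ and $N^*$ be the limits of $\mathcal W$ and $\mathcal W^*$ as $z\to i\infty$. By these identities they belong to the set $\TN$ of upper unitriangular matrices with nonnegative entries and $N_{13}\le N_{12}N_{23}$. This set consists of the products of letters of types $1$ and $2$. We can now write
\begin{equation}\label{eq:parfrac}
\begin{aligned}
W&=N_{23}+\sum_i\frac{a_i}{z+\lambda_i}, & W^*&=N^*_{12}+\sum_i\frac{a_i^*}{z+\lambda_i},\\
\tilde W&=N_{12}+\sum_j\frac{b_j}{z+\mu_j}, & \tilde W^*&=N^*_{23}+\sum_j\frac{b_j^*}{z+\mu_j},\\
Z&=N_{13}+\frac1{2z}+\sum_i\frac{a_i\tilde W(\lambda_i)}{z+\lambda_i},\quad & Z^*&=N^*_{13}+\frac1{2z}+\sum_i\frac{a^*_i\tilde W^*(\lambda_i)}{z+\lambda_i}.
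\end{aligned}
\end{equation}
As in \cite{LS}, evaluating $S_{21}S_{32}-S_{22}S_{31}=\tilde S_{31}(-z)$ and its twin at the eigenvalues yields
\begin{equation}\label{eq:star}
a_ia_i^*=\frac{\lambda_i\prod_j(1+\lambda_i/\mu_j)}{2\prod_{k\ne i}(1-\lambda_i/\lambda_k)^2},\qquad
b_jb_j^*=\frac{\mu_j\prod_i(1+\mu_j/\lambda_i)}{2\prod_{k\ne j}(1-\mu_j/\mu_k)^2}.
\end{equation}
In particular, all these residues are positive. Finally, $2W(0)=\int\gamma_3\,d\gamma_2$ and $2\tilde W^*(0)=\int(2-\gamma_3)\,d\gamma_2$. Hence the total masses of $g$ and $h$ are
\begin{equation}\label{eq:mass}
\gamma_2(T)=W(0)+\tilde W^*(0),\qquad\gamma_1(T)=\tilde W(0)+W^*(0).
\end{equation}

\begin{definition}
The \emph{spectral data} are $\mathbf r=(\{\lambda_i,a_i\},\{\mu_j,b_j\},N,N^*)$.
\end{definition}

By \eqref{eq:bruhat}--\eqref{eq:star}, knowing $\mathbf r$ is equivalent to knowing $S$. For interlacing measures, $N=e_1(b_\infty)$ and $N^*=e_2(b^*_\infty)$, so these are the spectral data of \cite{LS}.

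\section{The inverse spectral problem}

\subsection{Existence}

We use the main theorem of \cite{LS} in the following form. \emph{If $K\ge2$, then any $0<\lambda_1<\dots<\lambda_K$ and $0<\mu_1<\dots<\mu_{K-1}$, with any positive $a_i,b_j,b_\infty,b_\infty^*$, are the spectral data of a pair of interlacing measures.}

\begin{theorem}\label{thm:range}
Let $(\lambda_i)_{i=1}^p$ and $(\mu_j)_{j=1}^q$ be strictly increasing positive sequences, $0\le p,q\le\infty$. Let $a_i,b_j>0$ and $N,N^*\in\TN$. These are the spectral data of a normalized string if and only if the following conditions hold.
\begin{enumerate}
\item[(i)] $\sum1/\lambda_i+\sum1/\mu_j<\infty$ and, with $a_i^*,b_j^*$ defined by \eqref{eq:star},
\[
\sum_i\frac{a_i+a_i^*}{\lambda_i}+\sum_j\frac{b_j+b_j^*}{\mu_j}<\infty .
\]
\item[(ii)] $p\le2q+1$ and $q\le2p+1$.
\item[(iii)] If $p=2q+1<\infty$, there are $\beta,\beta^*>0$ with
\[
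\beta\beta^*=\frac{\prod\mu_j^2}{2\prod\lambda_i},\qquad Ne_1(-\beta)\in\TN,\qquad e_2(-\beta^*)N^*\in\TN .
\]
If $q=2p+1<\infty$, the same holds with $\lambda\leftrightarrow\mu$ and $e_1\leftrightarrow e_2$.
\end{enumerate}
\end{theorem}

\begin{proof}
When $p$ and $q$ are finite, put $c=\prod\mu_j^2/(2\prod\lambda_i)$.

\emph{Necessity.} Condition (i) follows from \eqref{eq:mass}. Suppose $q<\infty$. The twin of \eqref{eq:bruhat} gives
\[
\tilde S_{22}=\tilde W\tilde W^*\tilde S_{31}+A(-z)/\tilde A(z).
\]
If $\tilde S_{32}\equiv0$, then $q=0$ and $A(-z)=\tilde S_{22}$ has nonnegative coefficients, so $p=0$. Otherwise $\tilde S_{22}/\tilde S_{31}=(\tilde S_{22}/\tilde S_{32})\tilde W^*$ is bounded as $z\to i\infty$. Then $A(-z)=O(|z|^{2q+1})$ there, so $p\le2q+1$. Together with the twin statement this proves (ii).

If $p=2q+1$, then $\tilde S$ is a polynomial and $\tilde S/\tilde S_{31}\to\tilde N(E_{31}-cE_{22})\tilde N^*$ at infinity. This limit has nonnegative entries, so
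\[
\tilde N_{i3}\tilde N^*_{1k}\ge c\,\tilde N_{i2}\tilde N^*_{2k}\qquad(i=1,2;\ k=2,3).
\]
Hence there are $\beta,\beta^*$ with product $c$ such that $\tilde N_{i3}\ge\beta\tilde N_{i2}$ and $\tilde N^*_{1k}\ge\beta^*\tilde N^*_{2k}$ for these $i,k$. This says that $\tilde Ne_2(-\beta)$ and $e_1(-\beta^*)\tilde N^*$ lie in $\TN$. Taking twins gives (iii).

\emph{Sufficiency.} For data $\mathbf r$ satisfying (i), formulas \eqref{eq:bruhat}--\eqref{eq:star} define a matrix $S_{\mathbf r}(z)$ for nonreal $z$, from which $\mathbf r$ can be read off. We use two principles. First, suppose that data $\mathbf r_k$ are realized by strings with bounded masses \eqref{eq:mass}, and that $S_{\mathbf r_k}\to S_{\mathbf r}$. Then $\mathbf r$ is realized, by compactness. Second, attaching letters of types $1$ and $2$ at the ends of a string multiplies $N$ on the left and $N^*$ on the right by arbitrary elements of $\TN$, and changes no other data.

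Call $(p,q)$ \emph{good} if all data of this size that satisfy (i) and have $N=N^*=I$ are realized. The pair $(0,0)$ is good. Letting $b_\infty,b^*_\infty\to0$ in the theorem of \cite{LS} shows that $(K,K-1)$ is good for $K\ge2$. So is $(K-1,K)$, by taking twins.

Suppose that $(p,q+1)$ is finite and good. Take data of size $(p,q)$ with $N=N^*=I$, and add an eigenvalue $\mu\to\infty$ with residue $b$. By \eqref{eq:star}, the old starred residues converge to their original values, while
\[
(b/\mu)(b^*/\mu)\sim c\,\mu^{p-2q-1}.
\]
If $b/\mu\to\beta$ and $b^*/\mu\to\beta^*$, then \eqref{eq:parfrac} shows that the limit is the given data with $N=e_1(\beta)$ and $N^*=e_2(\beta^*)$.

When $p\le2q$, the choice $b=b^*$ gives $\beta=\beta^*=0$, so $(p,q)$ is good. Descending from $(p,p+1)$, we find that $(p,q)$ is good for $q\le p\le2q$. When $p=2q+1$, the pair $(p,q+1)$ is therefore good, and we can obtain any $\beta,\beta^*$ with product $c$. The second principle and the twin statements now settle all finite cases.

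Finally, let $p=q=\infty$ and $N=N^*=I$. Keep the first $K$ pairs $(\lambda_i,a_i)$ and the first $K-1$ pairs $(\mu_j,b_j)$. By \eqref{eq:star}, each starred residue of the truncated data increases with $K$ to its value for the full data. So (i) bounds the masses, and the Weyl functions converge by dominated convergence. Thus $(\infty,\infty)$ is good, and the second principle finishes the proof.
\end{proof}

\begin{remark}
For $p=1$ and $q=0$, condition (iii) gives $2\lambda_1b_\infty b_\infty^*\ge1$. This is the exceptional constraint found in \cite{LS} for $K=1$, with equality when the two atoms meet.
\end{remark}

\subsection{Comparison of two strings}\label{sec:compare}

Let $\gamma$ and $\hat\gamma$ be strings, not necessarily normalized, with the same transition matrix and hence the same $T$. Prolong both, at both ends, by a straight segment with increments $(1,1,1)$, and let $D$ be its propagator. For $0\le t\le T$, let $\phi$ be the first column of $U(t)D$, and let $\eta$ be the last row of $DU(T,t)$. Then $\Delta=\eta\phi=(DSD)_{31}$ is the same for both strings. Its zeros are simple and nonpositive, as before. Put
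\[
\psi(z)=J\tilde\eta(-z)^T,\qquad\chi(z)=\tilde\phi(-z)^TJ .
\]
By \eqref{eq:twin}, $\psi$ is the first column of $(DU(T,t))^{-1}$ and $\chi$ is the last row of $(U(t)D)^{-1}$. Hence
\begin{equation}\label{eq:pairings}
\chi\phi=\eta\psi=0,\qquad\chi\psi=\tilde\Delta(-z).
\end{equation}

Hatted quantities belong to $\hat\gamma$ and are evaluated at a point $s$. The entire matrix
\[
G=U(t)\hat U(s)^{-1}=U(T,t)^{-1}\hat U(T,s)
\]
satisfies $G\hat\phi=\phi$, $G\hat\psi=\psi$, $\eta G=\hat\eta$ and $\chi G=\hat\chi$. Since $\det G=1$, it also maps the column $\hat\chi\times\hat\eta$ to $\chi\times\eta$. Testing on the basis $\hat\phi,\hat\psi,\hat\chi\times\hat\eta$, we get
\begin{equation}\label{eq:G}
G=\frac{\phi\hat\eta}{\Delta(z)}+\frac{\psi\hat\chi}{\tilde\Delta(-z)}-\frac{(\chi\times\eta)(\hat\phi\times\hat\psi)}{\Delta(z)\tilde\Delta(-z)},
\end{equation}
where $\hat\phi\times\hat\psi$ is a row.

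We write $X\lesssim Y$ if $X\le C|z|^CY$ for $|z|\ge1$, with $C$ independent of $t,s,z$. We write $X\asymp Y$ if this holds both ways. At $z=1$ all components of $\phi$ and $\eta$ are positive and continuous in $t$. So Lemma~\ref{lem:sector} gives
\begin{equation}\label{eq:comparable}
|\phi_j|\asymp|\phi|,\quad|\eta_j|\asymp|\eta|,\quad|\Delta|\asymp|\phi||\eta|\qquad(|\arg z|\le\tfrac34\pi).
\end{equation}
It also gives, for $t'\le t$ and $z=ir$,
\begin{equation}\label{eq:monotone}
|U_{11}(t,t')|\,|\phi(t')|\lesssim|\phi(t)|,\qquad|U_{11}(t,t')|\ge1,
\end{equation}
the last because $U_{11}$ is a product of factors $1+z/x$ with $x>0$. Define
\[
f(r)=\frac{|\phi(t;ir)|}{|\hat\phi(s;ir)|},\qquad\tilde f(r)=\frac{|\tilde\phi(t;ir)|}{|\hat{\tilde\phi}(s;ir)|}.
\]

The next lemma is our substitute for the ordering theorem. The upper logarithmic density of $E\subset[1,\infty)$ is $\limsup_{R\to\infty}(\log R)^{-1}\int_{E\cap[1,R]}dr/r$.

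\begin{lemma}\label{lem:key}
There is a constant $C$, independent of $t$ and $s$, with the following property. If $\max(f,\tilde f)\le1$ on a set of upper logarithmic density greater than $\frac13$, then $\max(f,\tilde f)\le Cr^C$ for all $r\ge1$.
\end{lemma}

\begin{proof}
See Appendix~\ref{app:proof}.
\end{proof}

\begin{lemma}\label{lem:poly}
If $f\asymp1\asymp\tilde f$, then $G$ is a polynomial. If in addition $t$ and $s$ are left limit points of $\gamma$ and $\hat\gamma$, then $G=I$, and hence $s=t$.
\end{lemma}

\begin{proof}
By \eqref{eq:G} and \eqref{eq:comparable}, $\|G\|\lesssim f+1/\tilde f+\tilde f/f$ on the imaginary axis. Since $G$ has order less than $1$, it is a polynomial by the Phragm\'en--Lindel\"of principle.

The matrix $G(0)$ is upper unitriangular. So $\phi=G\hat\phi$ can be written as finite sums $\phi_i=\sum_{k\ge i}g_{ik}\hat\phi_k$, with constants $g_{i+3,k+3}=g_{ik}$ and $g_{ii}=1$. Let $k(i)$ be the largest $k$ with $g_{ik}\ne0$.

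Let $z\to+\infty$. Lemma~\ref{lem:end} for $\hat\gamma$ gives $\phi_i\sim g_{i,k(i)}\hat\phi_{k(i)}$. The same lemma for $\gamma$ then forces $k(i+1)>k(i)$. By periodicity, $k(i)=i+d$ for some $d\ge0$. Then $\det G$ has the leading term $\pm z^d\prod_{i=1}^3g_{i,i+d}$. Since $\det G=1$, we get $d=0$ and $G=I$.
\end{proof}

\subsection{Uniqueness}

Put
\[
\tau(t)=\int_0^t(\gamma_1'\gamma_2'\gamma_3')^{1/3}\,dt .
\]
This function is the same for a string and its twin. In the variable $y$ we have $d\tau=(g_{\rm ac}h_{\rm ac})^{1/3}dy$, where $g_{\rm ac}$ and $h_{\rm ac}$ are the densities of the absolutely continuous parts. The following is the analogue of Krein's formula for the exponential type of a string.

\begin{lemma}\label{lem:type}
As $r\to\infty$, $\log|\phi(t;ir)|\sim\cos\frac\pi6\,(1+\tau(t))\,r^{1/3}$.
\end{lemma}

\begin{proof}
First let $z=\rho^3>0$ and $\varphi_j=\rho^{-j}\phi_j$. Then $\varphi_{j+3}=\varphi_j>0$ and $\varphi_j'=\rho\gamma_j'\varphi_{j+1}$. At $t=0$, a direct computation of $D$ gives $\log\varphi_j=\rho+O(\log\rho)$. By the inequality of arithmetic and geometric means,
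\[
(\log\varphi_1\varphi_2\varphi_3)'=\rho\sum_j\gamma_j'\varphi_{j+1}/\varphi_j\ge3\rho\tau'.
\]
On the other hand, for smooth positive weights $\omega_j=\omega_{j+3}$,
\[
\Bigl(\log\sum_{j=1}^3\omega_j\varphi_j\Bigr)'\le C_\omega+\rho\max_j\frac{\gamma_j'\omega_j}{\omega_{j+1}} .
\]
There are measurable weights, bounded above and below, with $\omega_{j+1}/\omega_j=(\gamma_j'+\varepsilon)/\prod_i(\gamma_i'+\varepsilon)^{1/3}$. Approximate them boundedly and almost everywhere by smooth ones, and let $\varepsilon\to0$. In view of \eqref{eq:comparable}, the two estimates give $\log\phi_1\sim(1+\tau)\rho$.

Since $\phi_1$ is a product of factors $1+z/x$ with $x>0$, the functions $r^{-1/3}\log\phi_1(t;rz)$, $r\ge1$, are locally uniformly bounded in $\Omega$. By Vitali's theorem they converge to $(1+\tau)z^{1/3}$. Take $z=i$.
\end{proof}

\begin{theorem}\label{thm:tau}
If two strings have the same transition matrix, then $\hat U(t)=U(t)$, and so $\hat\gamma(t)=\gamma(t)$, at every point of the support of $d\tau$.
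\end{theorem}

\begin{proof}
The points $t>0$ with $\tau(t')<\tau(t)$ for all $t'<t$ are dense in the support, so it suffices to treat one of them. Lemma~\ref{lem:type} gives $\hat\tau(T)=\tau(T)$. Let $s$ be the smallest point with $\hat\tau(s)=\tau(t)$. Both $t$ and $s$ are left limit points.

For the pair $(t',s)$ with $t'<t$, Lemma~\ref{lem:type} shows that $f,\tilde f\to0$, so Lemma~\ref{lem:key} applies. Its bound is uniform, and letting $t'\to t$ gives $f,\tilde f\lesssim1$ for the pair $(t,s)$. Exchanging the strings gives $1/f,1/\tilde f\lesssim1$. Now apply Lemma~\ref{lem:poly}.
\end{proof}

\begin{corollary}\label{cor:unique}
Let $g,h$ be finite positive measures on $[-1,1]$.
\begin{enumerate}
\item[(a)] Suppose that every interval contains a set of positive Lebesgue measure on which $g_{\rm ac}h_{\rm ac}>0$. Then the spectral data determine $g$ and $h$, including their singular parts, among all pairs of finite positive measures.
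\item[(b)] If $g$ and $h$ have continuous densities, then the spectral data determine them if and only if their supports are equal.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) If $y$ is not an atom, there is exactly one $t$ with $\gamma_3(t)=1+y$, and it lies in the support of $d\tau$. So the distribution functions of $g$ and $h$ are determined almost everywhere.

(b) If the supports are equal, then $\{gh>0\}$ is dense in the common support. So $\gamma_1$ and $\gamma_2$ are constant on each gap of the support of $d\tau$. The curve $\hat\gamma$ is monotone and agrees with $\gamma$ at the ends of the gap, hence throughout it.

If the supports differ, there is an interval on which one density vanishes and the other is positive. The propagator across it involves only the zeroth and first moments of the latter. So a small perturbation that preserves these moments leaves $S$ unchanged.
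\end{proof}

\begin{remark}
Suppose that $g$ and $h$ are determined by their data, with $p=q=\infty$ and $N=N^*=I$. The proof of Theorem~\ref{thm:range} then gives a reconstruction procedure. Apply the explicit formulas of \cite{LS} to the truncated data, with $b_\infty=b^*_\infty=1/K$. The resulting interlacing measures converge weakly to $g$ and $h$, since every subsequential limit has the given data.
\end{remark}

\subsection{The cubic string and its dual}

Call a string \emph{symmetric} if $\gamma_1=\gamma_2$. For such strings no regularity is needed.

\begin{theorem}\label{thm:sym}
Two symmetric strings with the same transition matrix are equal.
\end{theorem}

\begin{proof}
The set of $t$ with $U(t)=\hat U(t)$ is closed and contains $0$ and $T$. If it is not all of $[0,T]$, restrict both strings to a complementary interval. We may thus assume that $T>0$ and that $U(t)\ne\hat U(t)$ for $0<t<T$, and we seek a contradiction. Note that $f=\tilde f$.

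A \emph{mass block} is a maximal interval on which $\gamma_3$ is constant; its propagator is $P(a)=\exp a(E_{12}+E_{23})$. A \emph{length block} is a maximal interval on which $\gamma_1$ is constant; its propagator is $e_3(l)$. If $[t',t]$ is not covered by finitely many blocks, then all Taylor coefficients of $U_{11}(t,t')$ are positive. By \eqref{eq:monotone}, $|\phi(t)|/|\phi(t')|$ then grows faster than any power of $r$ for $z=ir$.

\emph{Step 1: matching points.} For each $(t,s)$, one of the sets $\{f\le1\}$ and $\{f\ge1\}$ has upper logarithmic density at least $\frac12$. By Lemma~\ref{lem:key}, either $f\le Cr^C$ for all $r\ge1$, or $1/f\le Cr^C$ for all $r\ge1$. Both conditions are closed. After enlarging $C$, \eqref{eq:monotone} shows that the first holds at $s=T$ and the second at $s=0$. Since $[0,T]$ is connected, for every $t$ there is an $s$ at which both hold. We call such pairs $(t,s)$ \emph{matched}. They form a compact set.

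\emph{Step 2: interior limit points.} Suppose that $t<T$ is a left limit point of $\gamma$. Choose $t_k\uparrow t$ and matched pairs $(t_k,s_k)$ with $s_k\to s$. Then $(t,s)$ is matched, and $|\hat\phi(s)|/|\hat\phi(s_k)|\asymp|\phi(t)|/|\phi(t_k)|$ grows faster than any power. Hence $s_k<s$, and $[s_k,s]$ is not contained in a block. So $s$ is a left limit point of $\hat\gamma$, and Lemma~\ref{lem:poly} gives $U(t)=\hat U(t)$, a contradiction.

The same argument applies to $\hat\gamma$ and to the reversed strings. Thus both strings consist of alternating blocks, which can accumulate only at $0$ and $T$.

\emph{Step 3: the ends.} Apply Lemma~\ref{lem:end} to the prolonged string. As $z\to+\infty$, it shows that $\phi_2/\phi_3\to0$ at left limit points and at right ends of length blocks. It also shows that $\phi_3/(z\phi_1)\to0$ at left limit points and at right ends of mass blocks. Across $P(a)$ the first quotient increases by $a$, and across $e_3(l)$ the second increases by $l$. Therefore
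\begin{equation}\label{eq:read}
\lim\frac{\phi_2}{\phi_3}=a\ \text{ after a block }P(a),\qquad\lim\frac{\phi_3}{z\phi_1}=l\ \text{ after a block }e_3(l).
\end{equation}
Since $\phi(T)=\hat\phi(T)$, a last block in one string would also be the last block of the other, contrary to our assumption. By reversal there is no first block either. So both strings are doubly infinite sequences of blocks.

\emph{Step 4: doubly infinite sequences.} Let $t$ and $s$ be right ends of blocks $P(a)$ in $\gamma$ and $P(\hat a)$ in $\hat\gamma$. Let $\approx$ mean comparability up to constant factors for $z=ir$, $r\to\infty$.

By Step 3, $\phi/\phi_3\to(a^2/2,a,1)^T$. Hence $|\phi|$ gains a factor $\approx r$ from the end of one mass block to the end of the next. The quotients $\eta_j/\eta_1$ are bounded, so \eqref{eq:sector} gives $|\Delta|\approx|\phi||\eta|$, and likewise with hats. By symmetry $|\chi|=|\phi|$ and $|\psi|=|\eta|$ on the imaginary axis. Now \eqref{eq:G}, together with $G\hat\phi=\phi$ and $\chi G=\hat\chi$, yields
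\[
\|G\|\approx\max(f,1/f).
\]

A point matched with $t$ is interior, because $|\phi(t)|/|\phi(0)|$ and $|\phi(T)|/|\phi(t)|$ grow faster than any power. Only finitely many blocks separate it from $s$. So $G$ is a polynomial, say of degree $k$. As $f$ is continuous, $f\approx r^k$ or $f\approx r^{-k}$. Moving $s$ by $k$ mass blocks, we can arrange that $f\approx1$.

Then $G$ is constant, so $G=G(0)=P(c)$ for some real $c$. By \eqref{eq:read}, $a=\hat a+c$. Hence $P(-a)U(t)=P(-\hat a)\hat U(s)$, so $U$ and $\hat U$ agree at the left ends of the two blocks. This is the required contradiction.
\end{proof}

\begin{corollary}[Dual cubic string]\label{cor:novikov}
For $g=h$, the map $g\mapsto\{\lambda_i,a_i\}$ is a bijection from the finite positive measures on $(-1,1)$ onto the finite or infinite sequences with $0<\lambda_1<\lambda_2<\cdots$, $a_i>0$ and
\[
\sum_i\frac{1+a_i+a_i^*}{\lambda_i}<\infty,\qquad\text{where}\quad a_i^*=\frac{\lambda_i\prod_k(1+\lambda_i/\lambda_k)}{2a_i\prod_{k\ne i}(1-\lambda_i/\lambda_k)^2}.
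\]
\end{corollary}

\begin{proof}
A normalized symmetric string is its own twin, so $\mu_i=\lambda_i$, $b_i=a_i$ and $N=P(W(\infty))$. The computation leading to \eqref{eq:read} gives $W(\infty)=g(\{1\})$. By reversal, $N^*=P(g(\{-1\}))$. For measures on $(-1,1)$, the sequence $\{\lambda_i,a_i\}$ therefore determines $S$, and hence $g$ by Theorem~\ref{thm:sym}. The summability condition is Theorem~\ref{thm:range}(i).

Conversely, every finite sequence of this kind belongs to a measure with finitely many atoms in $(-1,1)$ \cite[Theorem~7.2]{HLS}. Truncate an infinite sequence and pass to the limit as in the proof of Theorem~\ref{thm:range}. The limit is symmetric and has $N=N^*=I$, so it has no atoms at $\pm1$.
\end{proof}

\begin{corollary}[Cubic string]\label{cor:dp}
Let $g$ be a finite positive measure on $(-1,1)$. Let $\phi$ solve $-\phi'''=\lambda g\phi$ with $\phi(-1)=\phi'(-1)=0$ and $\phi''(-1)=1$. Then the Weyl function $\phi'(1)/\phi(1)$ determines $g$.
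\end{corollary}

\begin{proof}
Use the symmetric string that traces $(1+y,1+y,g(-1,y])$. The last column of $S$ is $(\phi,\phi',\phi'')^T$ at $y=1$. Put $w=S_{23}/S_{13}$ and $k=S_{33}/S_{13}$.

By Lemmas~\ref{lem:sector} and~\ref{lem:end} and reversal, each of $k$, $S_{12}/S_{13}$ and $S_{11}/S_{13}$ is $z$ times a Stieltjes function that vanishes at infinity. Two such functions are equal if their difference is entire and vanishes at $0$.

Let $\hat g$ have the same $w$. Note that $S(0)=\hat S(0)=P(2)$. By \eqref{eq:twin}, $S(-z)^TJS(z)=J$, whence $k(z)+k(-z)=w(z)w(-z)$. So $k-\hat k$ is odd. It has no poles for $z\ge0$, so it is entire, and therefore zero. The entries of a column of $S$ have no common zero and have order less than $1$. Thus $w$ and $k$ determine the last column.

The entire matrix $B=S^{-1}\hat S$ therefore has last column $(0,0,1)^T$. It satisfies $B(0)=I$ and $B(-z)^TJB(z)=J$. Hence it is lower unitriangular, with $B_{21}(z)=B_{32}(-z)$. The first row of $\hat S=SB$ gives $B_{32}=\hat S_{12}/\hat S_{13}-S_{12}/S_{13}$, so $B_{32}=B_{21}=0$. Then $B_{31}=\hat S_{11}/\hat S_{13}-S_{11}/S_{13}=0$ as well. Thus $S=\hat S$, and Theorem~\ref{thm:sym} applies.
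\end{proof}

\subsection{Non-uniqueness}\label{sec:counter}

\begin{theorem}\label{thm:counter}
There are two different pairs $(g,h)$ and $(\hat g,\hat h)$ with the same spectral data, in which all four measures are finite, positive, non-atomic and have support $[-1,1]$. The pairs $(g,h)$ that have such a partner are dense among the normalized strings.
\end{theorem}

For types $i\ne j$ the letters satisfy Lusztig's braid relation (see \cite{LP})
\begin{equation}\label{eq:braid}
e_i(d)\,e_j(x)\,e_i(x')=e_j\Bigl(\frac{xx'}{d+x'}\Bigr)\,e_i(d+x')\,e_j\Bigl(\frac{dx}{d+x'}\Bigr).
\end{equation}
It is invariant under reversing the order of the letters and under permuting the types.

A \emph{word} is a finite sequence of letters of positive weight in which neighbours have different types. We identify it with the corresponding string. Its \emph{pattern} records whether the type goes up or down by $1$ modulo $3$ at each step. Applying \eqref{eq:braid} to the middle three of five letters turns the pattern ${+}{+}{-}{-}$ into ${-}{-}{+}{+}$.

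A \emph{couple} is a pair of words $(X,Y)$, connected by braid moves, with the same first type and with patterns ${+}^{2a}{-}^{2b}$ and ${-}^{2b}{+}^{2a}$, where $a,b\ge1$. Every word $X$ with such a pattern belongs to a couple. The words in a couple are different strings with the same transition matrix. The \emph{peak} of $X$ is the letter at which the pattern turns.

\begin{lemma}\label{lem:refine}
Let $(X,Y)$ be a couple, fix a point inside a letter of $X$, and let $\varepsilon>0$. There is a couple within distance $\varepsilon$ of $(X,Y)$ in whose first word all three types occur within $\varepsilon$ of that point. The same holds for the second word.
\end{lemma}

\begin{proof}
Let the letters of $X$ up to the peak have weights $x_0,\dots,x_{2a}$ and types $j,\dots,j+2a$. We define an operation (L). Put $e_{j+2}(d_0)e_{j+1}(d_0)$ in front of both words. In the first word, move the second new letter to the right by applying \eqref{eq:braid} $a$ times. For $0\le k<a$, the move replaces the weights $(d_k,x_{2k},x_{2k+1})$ by
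\begin{equation}\label{eq:move}
x_{2k}'=\frac{x_{2k}x_{2k+1}}{d_k+x_{2k+1}},\qquad x'_{2k+1}=d_k+x_{2k+1},\qquad d_{k+1}=\frac{d_kx_{2k}}{d_k+x_{2k+1}} .
\end{equation}
The letter $d_k$ has type $j+2k+1$. The first word becomes
\[
d_0,\ x_0',\dots,x_{2a-1}',\ d_a,\ x_{2a},\ \dots,
\]
with pattern ${+}^{2a}{-}^{2b+2}$ and peak $x'_{2a-1}$. The second has pattern ${-}^{2b+2}{+}^{2a}$, so we again have a couple. As $d_0\to0$, we have $x_k'\to x_k$ and $d_a\to0$.

Thus (L) changes the couple arbitrarily little. It moves the peak one letter to the left and inserts a short letter between the new and the old peak. Its mirror image (R) moves the peak one letter to the right. It inserts a short letter whose weight $\delta$ can be any sufficiently small positive number, and it leaves the old peak and all letters before it unchanged.

By repeating (L) or (R), we may assume that the given point lies in the peak $x_{2a}$ and divides it in the ratio $\vartheta:(1-\vartheta)$. Apply (R) and then (L). The last move of (L) now acts on $(d_a,x_{2a},\delta)$, where $d_a$ does not depend on $\delta$. Take $d_0$ small and $\delta=\vartheta d_a/(1-\vartheta)$. By \eqref{eq:move}, the result of that move is
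\[
\vartheta x_{2a},\qquad d_a+\delta,\qquad(1-\vartheta)x_{2a}.
\]
So the letter has been cut at the given point by a short letter of another type, which is the new peak. One more application of (L) inserts a short letter of the third type next to it.

For the second word, replace every type $j$ by $-j$; this exchanges the roles of the two words.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $\mathcal C$ be the closure of the set of couples in the space of pairs of strings. It is a complete metric space, and the two strings of each of its elements have the same transition matrix.

For rational $0<u<v$, consider the condition that either $T<v$ or $\gamma_j(u)<\gamma_j(v)$ for all $j$. Imposed on either member of the pair, it defines an open subset of $\mathcal C$, which is dense by Lemma~\ref{lem:refine}. By Baire's theorem, the pairs in which all six components are strictly increasing are dense in $\mathcal C$.

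Every string is a limit of words with pattern ${+}^{2a}{-}^2$. Choose a pair with strictly increasing components so close to the couple of such a word that its two members differ. Rescale $\gamma_3$ and $\hat\gamma_3$ by their common total to normalize them; this only rescales $z$. A normalized string with strictly increasing components is the graph of two non-atomic measures of full support, which completes the proof.
\end{proof}

\section{Concluding remarks}

For finite positive measures, the existence part of the Geng--Xue inverse problem is now settled. Uniqueness is settled for continuous densities and for the two reductions to one measure.

We have not characterized all pairs of singular measures that are determined by their data. Theorem~\ref{thm:counter} shows that the supports alone cannot decide this. Both behaviours are in fact dense. The diameter of the set of strings isospectral to $\gamma$ is upper semicontinuous in $\gamma$, by compactness. So by Corollary~\ref{cor:unique} the determined strings form a dense $G_\delta$ among the normalized strings, while the examples of Theorem~\ref{thm:counter} are dense as well. We do not know whether those examples can be chosen absolutely continuous.

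\appendix

\section{Proof of the comparison lemma}\label{app:proof}

We prove Lemma~\ref{lem:key} using Barry's theorem \cite{Barry}. \emph{If $V$ is a nonconstant subharmonic function in $\C$ of order $\rho$, and $0\le\rho<\alpha<1$, then the set of $r$ with $\min_{|z|=r}V>\cos(\pi\alpha)\max_{|z|=r}V$ has lower logarithmic density at least $1-\rho/\alpha$.}

Put
\[
F=\phi_1\hat\eta_1/\Delta,\qquad H(z)=\tilde F(-z).
\]
Then $F$ is analytic and zero-free in $\Omega$, and $H$ is so in $-\Omega$. Fix square roots of $F$ and $H$ in these domains. By \eqref{eq:comparable},
\begin{equation}\label{eq:F}
|F|\asymp|\phi|/|\hat\phi|\asymp|\hat\eta|/|\eta|\qquad(|\arg z|\le\tfrac34\pi).
\end{equation}
In particular, $|F|\asymp f$ and $|H|\asymp\tilde f$ at $z=\pm ir$. The plan is to show that $\log\max(|F|,|H|)$ is subharmonic up to a controlled error, in spite of the poles.

\subsection{Residues}

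Let $z_k\le-1$ be a zero of $\Delta$. We claim that
\begin{equation}\label{eq:res}
\bigl|\res_{z_k}F\bigr|\lesssim|H(z_k)|^{1/2}.
\end{equation}

Evaluate everything at $z_k$. By \eqref{eq:pairings}, $\phi$ and $\psi$ are linearly independent and $\eta$ annihilates both. So $\eta=c\,\phi\times\psi$ for some $c$. Multiplying by $G$ gives $\hat\eta=c\,\hat\phi\times\hat\psi$ with the same $c$.

Since $-z_k>0$, the twin of \eqref{eq:comparable} shows that $|\psi_j|\asymp|\psi|$, and that the three numbers $\chi_j\psi_j$ are positive and comparable in the sense of $\asymp$. The real numbers $x_j=\phi_j/\psi_j$ satisfy $\sum\chi_j\psi_jx_j=0$. After a cyclic renumbering and a change of sign, we may therefore assume that $x_1\ge0\ge x_2,x_3$. Then $x_1\asymp\max(|x_2|,|x_3|)$. Now
\[
\eta_2\phi_2=c\,\psi_1\psi_2\psi_3\,x_2(x_3-x_1),\qquad\eta_3\phi_3=c\,\psi_1\psi_2\psi_3\,x_3(x_1-x_2),
\]
and $|x_2(x_3-x_1)|\ge x_1|x_2|$, $|x_3(x_1-x_2)|\ge x_1|x_3|$. Hence
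\[
|c|\,|\phi|^2|\psi|\lesssim\max_j|\eta_j\phi_j| .
\]

Let $z=|z_k|e^{i\theta}\to z_k$ in \eqref{eq:sector}. Since $|z-z_k|=2|z_k|\cos\frac\theta2$, we get $|\eta_j\phi_j|\le2|z_k||\Delta'(z_k)|$. Thus $|c||\phi|^2|\psi|\lesssim|\Delta'|$, and likewise $|c||\hat\phi|^2|\hat\psi|\lesssim|\Delta'|$. Taking the geometric mean of these two bounds gives
\[
|\phi_1\hat\eta_1|\le|c|\,|\phi|\,|\hat\phi|\,|\hat\psi|\lesssim|\Delta'|\,\bigl(|\hat\psi|/|\psi|\bigr)^{1/2}.
\]
By the twin of \eqref{eq:F}, $|\hat\psi|/|\psi|\asymp|H(z_k)|$. This proves \eqref{eq:res}.

\subsection{A subharmonic function}

We have $\sum1/|z_k|<\infty$. So by \eqref{eq:res} there is an integer $\ell$, independent of $t$ and $s$, such that
\[
R(z)=\sum_{z_k\le-1}\frac{\res_{z_k}F}{\sqrt{H(z_k)}}\,\frac{(z/z_k)^\ell}{z-z_k}
\]
converges and satisfies $|R(z)|\le C|z|^\ell/\min_k|z-z_k|$. The function
\[
F_0=F-R\sqrt H
\]
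is analytic for $|z|>1$ off the positive axis. The twin construction gives $H_0=H-\tilde R(-z)\sqrt F$, which is analytic for $|z|>1$ off the negative axis.

Let $Q=\max(|F|,|H|,\nu|z|^\nu)$, where $\nu$ is a large constant. In the region $|z|\ge2$, $\frac\pi4\le|\arg z|\le\frac{3\pi}4$, we have
\begin{equation}\label{eq:close}
|F_0-F|+|H_0-H|\le C|z|^CQ^{1/2}\le\frac{Q}{10|z|},
\end{equation}
provided that $\nu$ is large enough. By \eqref{eq:F} we may also take $\nu$ so large that $Q(\pm ir)=\nu r^\nu$ whenever $f(r),\tilde f(r)\le1$. For $|z|\ge2$ define
\[
\begin{aligned}
u_+&=\log\max(|F|,|H_0|,\nu|z|^\nu)+\re(1/z), &&|\arg z|\le\tfrac34\pi,\\
u_-&=\log\max(|F_0|,|H|,\nu|z|^\nu)-\re(1/z), &&|\arg z|\ge\tfrac14\pi .
\end{aligned}
\]
Both are subharmonic in the interiors of their domains. On the overlap, \eqref{eq:close} shows that each logarithm is within $1/(9|z|)$ of $\log Q$. Hence $u_+>u_-$ near the rays $\arg z=\pm\frac\pi4$, and $u_->u_+$ near the rays $\arg z=\pm\frac{3\pi}4$.

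Let $u$ be the larger of $u_\pm$ on the overlap, and whichever is defined elsewhere. Then $u$ is continuous, and subharmonic for $|z|>2$. On the imaginary axis, $|u-\log Q|\le1$. On $|z|=2$ the function $u$ is bounded uniformly in $t$ and $s$, by continuity.

So there is a constant $C_1$, independent of $t$ and $s$, such that
\[
V=\max\bigl(0,\ u-\nu\log|z|-C_1\bigr)
\]
vanishes near $|z|=2$, and at $z=\pm ir$ whenever $r\ge2$ and $f(r),\tilde f(r)\le1$. Extended by zero, $V$ is subharmonic in $\C$.

Its order is at most $\frac13$. Indeed, remove a disc of radius $|\zeta|^{-2}$ around each nonzero zero $\zeta$ of $\Delta(z)\tilde\Delta(-z)$. Outside these discs, the standard lower bound for canonical products shows that $F,H,F_0,H_0$ are $O(\exp|z|^{1/3+\varepsilon})$. The radii have a finite sum, so circles avoiding the discs occur with bounded gaps. The maximum principle then gives $V=O(|z|^{1/3+\varepsilon})$ everywhere.

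\subsection{Conclusion of the proof}

The function $V(z)+V(-z)$ is a nonnegative subharmonic function of $z^2$, of order at most $\frac16$, and it vanishes near the origin. Suppose that it is not identically zero. Barry's theorem with $\alpha=\frac12$ then shows that its minimum on circles is positive for a set of radii of lower logarithmic density at least $\frac23$.

By hypothesis, however, this minimum is zero for a set of radii of upper logarithmic density greater than $\frac13$. (Squaring the radii does not change logarithmic densities.) Hence $V\equiv0$. So $Q(ir)\le e^{C_1+1}r^\nu$ for $r\ge2$, and \eqref{eq:F} gives $\max(f,\tilde f)\le Cr^C$ with $C$ independent of $t$ and $s$. The range $1\le r\le2$ is covered by continuity. \qed

\section{Guide to notation}\label{app:notation}

\begin{center}
\begin{tabular}{l|l}
Strings $\gamma$, twins, left limit points, $z=-\lambda$ & Section 2.1\\
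Propagator $U$, transition matrix $S$, letters $e_j(a)$ & Section 2.2\\
Weyl functions $W,Z,W^*,Z^*$; $A$, $\tilde A$; $\TN$ & Section 2.3\\
Spectral data $\lambda_i,a_i,\mu_j,b_j,N,N^*$; $a_i^*,b_j^*$ & \eqref{eq:parfrac}, \eqref{eq:star}\\
$\phi,\eta,\psi,\chi,\Delta,G,f,\tilde f$; $\lesssim$, $\asymp$ & Section~\ref{sec:compare}\\
$\tau(t)$ & Section 3.3\\
Symmetric strings, blocks, $P(a)$ & Section 3.4\\
Words, patterns, couples, (L), (R) & Section~\ref{sec:counter}
\end{tabular}
\end{center}

\end{document}
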